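\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[theorem]{}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Gm}{\widehat{\mathbb{G}}_m}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SO}{SO}
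\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Picard ranks in families of surfaces and Green's density theorem modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sX\to V$ be a family of smooth projective surfaces of geometric genus $p_g\geq 2$ over a number field, with big monodromy and more than $(r+1)p_g$ moduli. We prove that, modulo every sufficiently large prime, the fibers whose Picard rank jumps by at least $r$ are Zariski dense in $V$. The same holds whenever a single Noether--Lefschetz component, carrying one extra class, has big monodromy and more than $rp_g$ moduli. We make no assumption on the reductions, and use neither Shimura varieties nor the Tate conjecture. The main step is an analogue of Green's infinitesimal density criterion in characteristic $p$. As applications, we treat surfaces in Fano threefolds, quintic surfaces, and Mordell--Weil ranks of elliptic surfaces.
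\end{abstract}

\maketitle

\section{Introduction}

\subsection{Families of surfaces}

A divisor class on a complex surface imposes at most $p_g$ conditions on its deformations. Green observed that if, in a given family, one class imposes $p_g$ independent conditions, then the fibers with extra divisor classes are dense (see \cite{CHM} and \cite[\S5.3.4]{Voi03}). His proof perturbs the class inside real cohomology and uses the density of $\bQ$ in $\mathbb{R}$.

This argument has no meaning over $\overline{\bF}_p$, and its conclusion cannot simply be reduced modulo $p$. Each of the countably many Noether--Lefschetz components survives modulo almost all primes, but the excluded primes depend on the component. For a fixed $p$, all the components might reduce into one proper closed subset, or leave the base altogether.

For K3 surfaces, Maulik, Shankar and Tang \cite{MST} produced infinitely many jumps on generically ordinary proper curves by intersecting with the special divisors of an orthogonal Shimura variety. For a general family with $p_g\geq2$ there is no such Shimura variety. In this paper we obtain density for such families by a different mechanism.

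We first fix some terminology. For a smooth projective family of surfaces over an irreducible variety $Y$ over an algebraically closed field, let $\rho(Y)$ be the Picard rank of the geometric generic fiber. Let $\NL_r(Y)$ be the set of closed points where the Picard rank is at least $\rho(Y)+r$. Over $\bC$, let $T_Y$ be the orthogonal complement of the generic N\'eron--Severi group in $H^2(-,\bQ)$, which is a local system on the smooth locus of $Y$. We say that $Y$ has \emph{big monodromy} if the Zariski closure of the monodromy group of $T_Y$ contains $\SO(T_Y)$. The \emph{number of moduli} $m(Y)$ is the generic rank of the period map of $T_Y$.

In the next three theorems, $V$ is a smooth, geometrically connected, quasi-projective variety over a number field $E\subset\bC$, and $\sX\to V$ is a smooth projective family of surfaces with $p_g\geq2$. We fix a model over some $\cO_E[1/N]$ and write $V_\fp$ for its geometric fiber at a prime $\fp$.

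\begin{theorem}\label{thm_main}
Let $r\geq1$. Suppose that $V_\bC$ has big monodromy and $m(V_\bC)>(r+1)p_g$. Then $\NL_r(V_\fp)$ is Zariski dense in $V_\fp$ for all but finitely many $\fp$.
\end{theorem}

The expected codimension of $\NL_r$ is $rp_g$, so we pay for one auxiliary class. Many families carry a class that costs far fewer than $p_g$ conditions. The next theorem, from which Theorem \ref{thm_main} will be deduced, lets us use it.

\begin{theorem}\label{thm_seed}
Let $r\geq 1$. Suppose that there is an irreducible closed subvariety $\Delta\subset V_\bC$ with big monodromy such that $\rho(\Delta)=\rho(V_\bC)+1$ and $m(\Delta)>rp_g$. Then $\NL_r(V_\fp)$ is Zariski dense in $V_\fp$ for all but finitely many $\fp$.
\end{theorem}

When $r=1$, the Tate conjecture supplies the auxiliary class at no cost. This is the only conditional statement in the paper.

\begin{theorem}\label{thm_Tate}
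Suppose that $V_\bC$ has big monodromy and $m(V_\bC)>p_g$. If the fibers of the model over finite fields satisfy the Tate conjecture, then $\NL_1(V_\fp)$ is Zariski dense in $V_\fp$ for all but finitely many $\fp$.
\end{theorem}

Here are some unconditional consequences.

\begin{corollary}\label{cor_ex}
\begin{enumerate}
\item Let $Z$ be a smooth projective threefold over a number field with $H^2(Z,\cO_Z)=0$, and let $H$ be an ample divisor with $K_Z\cdot H^2<0$; for example, $Z$ may be any Fano threefold. Fix $d\gg0$. For all but finitely many $\fp$, the smooth surfaces in $Z_\fp$ of class $dH$ whose Picard rank exceeds the generic one are Zariski dense in $|dH|$.
\item For $p\gg0$, the smooth quintic surfaces in $\bP^3_{\overline{\bF}_p}$ of Picard rank at least $9$ are Zariski dense among all quintics.
\item Fix $n\geq3$. For $p\gg0$, the pairs $(a,b)$ for which $y^2=x^3+ax+b$ has rank at least $9$ over $\overline{\bF}_p(t)$ are Zariski dense in the space of pairs of polynomials with $\deg a\leq4n$ and $\deg b\leq6n$.
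\end{enumerate}
\end{corollary}

Our results stop short of the full analogue of Green's theorem. We do not treat families with exactly $p_g$ moduli, which is the borderline situation of \cite{MST}, and we do not determine the excluded primes.

\subsection{An infinitesimal criterion in characteristic $p$}

The theorems above rest on a criterion which holds for every $p$ and does not require a lift to characteristic zero. Let $k$ be algebraically closed of characteristic $p$, and let $\sX\to V$ be a smooth projective family of surfaces over a smooth connected $k$-variety, with $H^2(\sX_x,\cO)\neq0$. We assume that the family is \emph{good} in the sense of \S\ref{par_good}, which excludes pathologies of Hodge cohomology and of the Picard scheme. A line bundle $L$ on a fiber $\sX_x$ defines the first order obstruction map
\[\kappa_L\colon T_xV\longrightarrow H^2(\sX_x,\cO).\]
We call $x$ \emph{weakly ordinary} if Frobenius acts bijectively on $H^2(\sX_x,\cO)$.

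\begin{theorem}\label{thm_crit}
Suppose that there are a weakly ordinary point $x\in V(k)$ and line bundles $L_1,\dots,L_r,M$ on $\sX_x$ such that
\[(\kappa_{L_1},\dots,\kappa_{L_r},\kappa_M)\colon T_xV\longrightarrow H^2(\sX_x,\cO)^{r+1}\]
is surjective. Then $\NL_r(V)$ is Zariski dense in $V$.
\end{theorem}

We will prove a sharper form, Theorem \ref{thm_local}, which asks much less of $M$.

\subsection{Outline of the proofs}

Take $r=1$ and put $h=p_g$. There are three steps.

\begin{enumerate}
\item Near a weakly ordinary point, the formal Brauer group is $\Gm^h$. The obstruction to deforming a line bundle $L$ is therefore an $h$-tuple $q(L)$ of power series, multiplicative in $L$. In place of Green's archimedean perturbation we use a $p$-adic one, replacing $L$ by $L\otimes M^{-a}$ with $p\mid a$. This bundle deforms along the locus $q(L)=q(M)^a$. We show that these loci are Zariski dense as soon as the entries of $q(M)$ are independent over $\bZ_p$ along $q(L)=1$. Over $\bC$, the corresponding germs would all lie in an analytic family with one parameter. In characteristic $p$ they behave like graphs of powers of Frobenius, and they fill all $h$ normal directions.

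\item We need a weakly ordinary point, and we need the independence of the entries of $q(M)$. The failure of either property produces a horizontal section of $\bigwedge^hH^2_{\dR}$ whose projection to $\bigwedge^hH^2(\cO)$ vanishes to high order. Big monodromy bounds this order over $\bC$, and the bound persists modulo large primes.

\item Hodge theory provides two nested Noether--Lefschetz loci $\Sigma\subset W$ in $V_\bC$, both with big monodromy, such that $L$ lives on $W$ and $M$ lives on $\Sigma$. Only these two loci have to be reduced modulo $p$, which is why only finitely many primes are lost.
\end{enumerate}

\subsection{Previous work}

Over $\bC$, Khelifa--Urbanik \cite{KU} and Eterovi\'c--Scanlon \cite{ES} replaced Green's infinitesimal hypothesis by a dimension count, and Baldi--Klingler--Ullmo \cite{BKU,BKU2} proved that atypical components of positive period dimension are not dense. We use these results in step (3). The complex versions of parts (1) and (3) of Corollary \ref{cor_ex}, for one extra class, go back to Voisin \cite{Voi06} and Cox \cite{Cox}.

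In characteristic $p$, the theorem of \cite{MST} was extended to non-proper curves by Tayou \cite{Tay} and to non-ordinary families by Jiang--Shankar--Yang \cite{JSY}. The closest work to ours is that of Urbanik--Yang \cite{UY}. Among other things, they prove that split Jacobians are dense in the moduli space of curves modulo large primes, by an induction through the boundary. They also point out that the degeneration argument of Ciliberto--Harris--Miranda \cite{CHM}, which gives the density of $\NL_1$ for surfaces in $\bP^3$, works over any field. Our argument uses no boundary, and so applies to families about which nothing is known beyond their monodromy and number of moduli.

Several ingredients are borrowed. The obstruction with values in the formal Brauer group is due to Artin \cite{Art}, and its relation with crystalline Chern classes appears in \cite{Del81,BO}. Playing the scale $p^n$ against the scale $p^{2n}$ is modeled on Chai's rigidity theorem \cite{Chai}. Transporting a statement about jets of period maps from $\bC$ to large characteristic is a method of Urbanik and Yang \cite{Urb,UY}; we combine it with Katz's conjugate filtration \cite{Katz}.

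\subsection{Organization of paper}

We describe the obstruction map in \S\ref{sec_Br} and prove Theorem \ref{thm_crit} in \S\ref{sec_local}. Steps (2) and (3) are carried out in \S\ref{sec_red} and \S\ref{sec_Hodge}. The main theorems are assembled in \S\ref{sec_pf}, and Corollary \ref{cor_ex} is proved in \S\ref{sec_app}.

\subsection*{Notation}
Surfaces are geometrically connected, and $h=\dim H^2(\sX_x,\cO)$. The letter $k$ denotes an algebraically closed field of characteristic $p$.

\section{The formal Brauer group and deformations of line bundles}\label{sec_Br}

\begin{para}\label{par_good}
A smooth projective family of surfaces $f\colon\sX\to V$ is \emph{good} if its relative Hodge and de Rham cohomology sheaves are locally free, the Hodge--de Rham spectral sequence degenerates on the family and on its fibers, and $\Pic^\tau_{\sX/V}$ is smooth over $V$. Every family over a smooth variety in characteristic zero is good. Hence so is any model of it over a finitely generated ring, after localizing the ring.

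Write $\cH=H^2_{\dR}(\sX/V)$, with its Gauss--Manin connection $\nabla$, and let
\[\pi\colon\cH\longrightarrow\cH/\Fil^1=R^2f_*\cO\]
be the projection. The map $\pi\circ\nabla$ is $\cO_V$-linear on $\Fil^1$, so each $v\in\Fil^1\cH_x$ defines a map $\kappa_v\colon T_xV\to H^2(\sX_x,\cO)$. We put $\kappa_L=\kappa_{c_1(L)}$.
\end{para}

\begin{para}\label{par_ob}
For the rest of this section and the next, $\sX\to V$ is a good family with $h\geq1$ over a smooth connected $k$-variety. Fix $x\in V(k)$, and put $X=\sX_x$ and $S=\widehat{\cO}_{V,x}$, with maximal ideal $\fm$.

Let $A$ be an Artinian quotient of $S$. The formal Brauer group of $\sX_A$ is the functor
\[\Phi_A(N)=H^2(X,\,1+N\otimes_A\cO_{\sX_A})\]
on nilpotent $A$-algebras. It is right exact because $X$ is a surface, and left exact because $\Pic^\tau$ is smooth. It is thus a smooth formal group of dimension $h$, with Lie algebra $H^2(\sX_A,\cO)$ and Cartier module $H^2(\sX_A,W\cO)$, and it commutes with base change \cite[II]{AM}. The $\Phi_A$ define a formal group $\Phi$ over $S$.

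The exact sequences $1\to1+\fm_A\cO_{\sX_A}\to\cO_{\sX_A}^\times\to\cO_X^\times\to1$ give a homomorphism
\[\mathrm{ob}\colon\Pic(X)\longrightarrow\Phi(\fm),\]
and $L$ extends to $\sX_A$ if and only if $\mathrm{ob}(L)$ vanishes in $\Phi_A(\fm_A)$. The same is true for an arbitrary quotient of $S$. Indeed, the smoothness of $\Pic^\tau$ allows us to choose the extensions over Artinian quotients compatibly, and Grothendieck's existence theorem applies. The smoothness also shows that $\mathrm{ob}$ kills $\Pic^\tau(X)$.
\end{para}

\begin{lemma}\label{lem_Gm}
If $x$ is weakly ordinary, then $\Phi\cong\Gm^h$ over $S$. For any such isomorphism, the resulting basis $e_1,\dots,e_h$ of $H^2(\sX_S,\cO)$ is fixed by Frobenius.
\end{lemma}

\begin{proof}
In characteristic $p$, the Frobenius of a Cartier module commutes with the Verschiebung, and so induces an operator on the Lie algebra. For $\Phi$ this operator is the Frobenius of $H^2(\cO)$. For $\Gm^h$ it fixes the standard basis. This proves the second assertion.

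If the operator is bijective on the closed fiber, then $\Phi_k$ is of multiplicative type, so $\Phi_k\cong\Gm^h$. Formal tori have no nontrivial deformations, which gives the first assertion.
\end{proof}

From now on $x$ is weakly ordinary. We fix an isomorphism as in the lemma and write
\[\mathrm{ob}(L)=q(L)=(q_1(L),\dots,q_h(L))\in(1+\fm)^h.\]
Note that $1+\fm$ is a torsion-free $\bZ_p$-module, and that we may change the isomorphism by any element of $\GL_h(\bZ_p)$.

For $s\leq p$, each $c\in\cH_x$ has a unique \emph{horizontal extension} $\tilde c\in\cH\otimes S/\fm^s$, characterized by $\tilde c\equiv c \bmod\fm$ and $\nabla\tilde c\equiv0\bmod\fm^{s-1}$.

\begin{lemma}\label{lem_log}
Let $s\leq p$ and $c=c_1(L)$. Up to a universal sign,
\[\pi(\tilde c)\equiv\sum_{j=1}^h\log q_j(L)\cdot e_j\pmod{\fm^s},\]
where $\log$ is truncated in degrees less than $p$. In particular, the differential of $q(L)$ at $x$ is $\pm\kappa_L$.
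\end{lemma}

\begin{proof}
Put $A=S/\fm^s$. Give $\fm_A$ the divided powers $\gamma_n(z)=z^n/n!$ for $n<p$ and $\gamma_n=0$ for $n\geq p$. Under the identifications
\[H^2_{\dR}(X/k)\otimes_kA=H^2_{\mathrm{cris}}(X/A)=H^2_{\dR}(\sX_A/A),\]
the crystalline Chern class of $L$ corresponds to $c\otimes1$ on the left and to $\tilde c$ on the right.

Let $J$ be the kernel of $\cO_{X/A}\to\cO_X$ on the crystalline site. By definition, the Chern class is obtained by applying the boundary map $H^1(\cO_X^\times)\to H^2(1+J)$ and then $\log\colon1+J\to\cO_{X/A}$. Restricting to the thickening $\sX_A$, we find that $\pi(\tilde c)$ is the image of $\mathrm{ob}(L)$ under
\[\log\colon H^2(1+\fm_A\cO_{\sX_A})\longrightarrow H^2(\fm_A\cO_{\sX_A}).\]

This last map is defined on $\Phi_A(N)$ whenever $N^p=0$. It is additive, natural in $N$, and equal to the identity when $N^2=0$. The coordinatewise logarithm of $\Gm^h$ has the same properties. The two agree, because an additive polynomial of degree less than $p$ is linear. The final assertion is the case $s=2$.
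\end{proof}

\begin{lemma}\label{lem_jump}
Let $L_1,\dots,L_r\in\Pic(X)$ be such that $q(L_1),\dots,q(L_r)$ are multiplicatively independent in $(1+\fm)^h$. Let $B$ be an integral quotient of $S$ in which every $q_j(L_i)$ becomes $1$. Then every closed point in the Zariski closure of the image of $\Spec B\to V$ lies in $\NL_r(V)$.
\end{lemma}

\begin{proof}
The Galois group of $\Frac S$ acts trivially on the $\ell$-adic cohomology of the geometric generic fiber of $\sX_S$, since $\Spec S$ is simply connected. So every divisor class on that fiber has a multiple defined over $\Frac S$, and this multiple extends to the regular scheme $\sX_S$. We obtain line bundles $N_1,\dots,N_{\rho(V)}$ on $\sX_S$ whose restrictions are independent in $\NS(X)_\bQ$.

The map $q$ kills these restrictions and kills $\Pic^\tau(X)$. Hence the $N_j$ and the $L_i$ together are independent in $\NS(X)_\bQ$. All of them extend to $\sX_B$, so the geometric generic fiber of $\sX_B$ has Picard rank at least $\rho(V)+r$. Picard ranks do not decrease under specialization.
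\end{proof}

\section{Proof of Theorem \ref{thm_crit}}\label{sec_local}

We begin with a uniqueness statement for power series. Let $B=k[[w_1,\dots,w_e]]$, with maximal ideal $\fn$. Let $Y=(Y_{ij})$ be variables, where $1\leq i\leq r$ and $1\leq j\leq h$.

\begin{lemma}\label{lem_unique}
Let $\beta_1,\dots,\beta_h\in1+\fn$ be independent over $\bZ_p$, and let $F\in B[[Y]]$. Suppose that
\[F\big((\beta_j^{a_i}-1)_{i,j}\big)\in\fn^{p^{2n}}\qquad\text{for all $n\geq1$ and all $a\in(p^n\bZ)^r$.}\]
Then $F=0$.
\end{lemma}

\begin{proof}
Let $K$ be the completion of $\Frac B$ for the valuation $\ord$ given by the $\fn$-adic order. Put $G=\bZ_p^{rh}$. Since $(1+Y_{ij})^{p^t}-1=Y_{ij}^{p^t}$, sending $\lambda\in G$ to $\prod(1+Y_{ij})^{\lambda_{ij}}$ identifies $B[[Y]]$ with $\varprojlim_tB[G/p^tG]$. Thus $F$ corresponds to a $B$-valued measure $\mu$ on $G$. Any continuous function $\phi\colon G\to K$ can be integrated against $\mu$, and $\ord\int\phi\,d\mu\geq\inf\ord\phi$.

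Define continuous functions $z_i\colon G\to K$ by $z_i(\lambda)=\prod_j\beta_j^{\lambda_{ij}}$. Then
\[F\big((\beta_j^{a_i}-1)_{i,j}\big)=\int_Gz_1^{a_1}\cdots z_r^{a_r}\,d\mu.\]
By the independence of the $\beta_j$, the functions $z_1,\dots,z_r$ separate the points of $G$. Kaplansky's non-archimedean Stone--Weierstrass theorem \cite{Kap} then says that $K[z_1,\dots,z_r]$ is uniformly dense in the space of continuous functions $G\to K$.

Let $O\subset G$ be compact and open. Choose a polynomial $P$ with $\ord(P(z)-1_O)\geq1$ everywhere on $G$, and choose $c$ such that all coefficients of $P$ have order at least $-c$. We are in characteristic $p$, so
\[\ord\big(P(z)^{p^n}-1_O\big)\geq p^n.\]
Moreover $P(z)^{p^n}$ is a polynomial in the $z_i^{p^n}$ whose coefficients have order at least $-cp^n$. Integrating and using the hypothesis, we get
\[\ord\mu(O)\geq\min\{p^n,\ p^{2n}-cp^n\}\]
for every $n$. Hence $\mu(O)=0$ for all $O$, and $F=0$.
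\end{proof}

\begin{theorem}\label{thm_local}
Let $x$ be weakly ordinary, and let $L_1,\dots,L_r,M\in\Pic(X)$. Assume that
\begin{enumerate}
\item $(\kappa_{L_1},\dots,\kappa_{L_r})\colon T_xV\to H^2(X,\cO)^r$ is surjective;
\item the images of $q_1(M),\dots,q_h(M)$ in $S/(q_j(L_i)-1)_{i,j}$ are multiplicatively independent over $\bZ_p$.
\end{enumerate}
Then $\NL_r(V)$ is Zariski dense in $V$.
\end{theorem}

\begin{proof}
By (1) and Lemma \ref{lem_log}, the elements $Y_{ij}=q_j(L_i)-1$ are part of a coordinate system. So we may write $S=B[[Y]]$ with $B=k[[w]]$. Write $q_j(M)=b_j(w,Y)$ and $\beta_j=b_j(w,0)$. By (2), the $\beta_j$ are independent over $\bZ_p$.

For $a\in(p\bZ)^r$, put $L_i^{(a)}=L_i\otimes M^{-a_i}$. Then
\[q_j(L_i^{(a)})=(1+Y_{ij})\,b_j^{-a_i}\equiv1+Y_{ij}\pmod{\fm^2}.\]
Hence the elements $q_j(L_i^{(a)})-1$, together with $w$, again form a coordinate system. Let $I_a\subset S$ be the ideal they generate, so that $B\to S/I_a$ is an isomorphism. Lemma \ref{lem_jump} applies to the bundles $L_i^{(a)}$ and the quotient $S/I_a$. Therefore any regular function near $x$ which vanishes on $\NL_r(V)$ lies in every $I_a$, and it suffices to prove that $\bigcap_aI_a=0$.

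Let $Y(a)\in\fn^{\oplus rh}$ be the image of $Y$ in $S/I_a=B$. It satisfies
\[1+Y_{ij}(a)=b_j(w,Y(a))^{a_i}.\]
Suppose that $a\in(p^n\bZ)^r$. The right side is the $p^n$-th power of an element of $1+\fn$, so $Y_{ij}(a)\in\fn^{p^n}$. It follows that $b_j(w,Y(a))\equiv\beta_j\bmod\fn^{p^n}$. Raising this congruence to the power $a_i$ gives
\[1+Y_{ij}(a)\equiv\beta_j^{a_i}\pmod{\fn^{p^{2n}}}.\]
An element $F\in\bigcap_aI_a$ satisfies $F(Y(a))=0$ for all $a$. It therefore satisfies the hypothesis of Lemma \ref{lem_unique}, and so $F=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_crit}]
By Lemma \ref{lem_log}, the elements $q_j(L_i)-1$ and $q_j(M)-1$ together are part of a coordinate system of $S$. Both hypotheses of Theorem \ref{thm_local} follow.
\end{proof}

\section{Reduction modulo large primes}\label{sec_red}

In this section we show that big monodromy over $\bC$ yields weak ordinarity, and hypothesis (2) of Theorem \ref{thm_local}, in all large characteristics. From now on $h\geq2$.

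\begin{para}\label{par_spread}
Let $Y$ be a smooth connected complex variety carrying a smooth projective family of surfaces $f\colon\sX\to Y$ with big monodromy. Suppose that we are given line bundles $N_1,\dots,N_{\rho(Y)}$ on $\sX$ whose classes form a $\bQ$-basis of the N\'eron--Severi group of the geometric generic fiber. Such bundles always exist after a finite \'etale cover of $Y$.

We have $\rk T_Y>2h$. Otherwise $T_Y$ would have no $(1,1)$-part, so $\Fil^2$ would be flat by Griffiths transversality, contradicting big monodromy.

Spread these data out over a finitely generated subring $R\subset\bC$. After localizing $R$, we may assume that $Y$ is smooth over $R$ with nonempty geometrically connected fibers, that the family is good, and that $\det(N_i\cdot N_j)$ is invertible in $R$. Let $\cT\subset\cH$ be the orthogonal complement of the classes $c_1(N_i)$. It is a direct summand, it is stable under $\nabla$, and it surjects onto $R^2f_*\cO$. We write
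\[\pi_h\colon\textstyle\bigwedge^h\cT\longrightarrow\det R^2f_*\cO\]
for the induced surjection.
\end{para}

\begin{lemma}\label{lem_mult}
There is an integer $s$ such that the following holds after localizing $R$, with $s!$ invertible. Let $R\to k$ be a homomorphism, let $y\in Y(k)$, and let $0\neq\xi\in\bigwedge^h\cT_y$. Then the horizontal extension $\tilde\xi$ satisfies $\pi_h(\tilde\xi)\not\equiv0\bmod\fm_y^s$.
\end{lemma}

\begin{proof}
Once $s!$ is inverted, the Taylor expansion of $\nabla$ defines a map of vector bundles $j_s$ from $\bigwedge^h\cT$ to the bundle of $(s-1)$-jets of $\det R^2f_*\cO$. Its fiber at $y$ is $\xi\mapsto\pi_h(\tilde\xi)\bmod\fm_y^s$.

Let $y\in Y(\bC)$. The intersection of the kernels of all the $j_{s,y}$ consists of the vectors whose flat analytic extension is killed by $\pi_h$ near $y$, and hence on the whole universal cover. This is a monodromy-invariant subspace of $\bigwedge^hT_{Y,y}\otimes\bC$, and it is proper because $\pi_h\neq0$. Since $2h<\rk T_Y$, the group $\SO(T_Y)$ acts absolutely irreducibly on $\bigwedge^hT_Y$. So the subspace is zero, and $j_{s,y}$ is injective for large $s$.

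The loci in $Y_\bC$ where $j_s$ is not injective form a decreasing sequence of Zariski closed sets with empty intersection. So one of them is empty. For that $s$, the corresponding closed subset of the model $Y$ misses the generic fiber over $R$, and it becomes empty after localizing $R$.
\end{proof}

\begin{proposition}\label{prop_red}
After localizing $R$, the following hold for every homomorphism $R\to k$.
\begin{enumerate}
\item The weakly ordinary points form a dense open subset of $Y_k$.
\item Let $y\in Y(k)$ be weakly ordinary, and let $M$ be a line bundle on $\sX_y$ with $0\neq c_1(M)\in\cT_y$. Then $q_1(M),\dots,q_h(M)\in\widehat{\cO}_{Y_k,y}$ are multiplicatively independent over $\bZ_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $s$ and $R$ as in Lemma \ref{lem_mult}, so that $s<p$. Let $\sigma$ be the absolute Frobenius of $Y_k$. The first step of the conjugate filtration is a map
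\[\varphi\colon\sigma^*R^2f_*\cO\longrightarrow\cH.\]
For a local section $e$ of $R^2f_*\cO$, the section $\varphi(\sigma^*e)$ is horizontal, and its image under $\pi$ is the Frobenius of $e$ \cite[\S2.3]{Katz}. The map $\varphi$ is injective on fibers, since the degeneration of the Hodge spectral sequence forces that of the conjugate spectral sequence.

We claim that $\varphi$ lands in $\cT$. On a fiber $X$, its image comes from $H^2(\tau_{\leq0}\Omega_X^\bullet)$, while Chern classes come from $H^2(\tau_{\leq1}\Omega_X^\bullet)$. Their products come from $H^4(\tau_{\leq1}\Omega_X^\bullet)$, which vanishes because $\dim X=2$. This proves the claim.

(1) Let $e_1,\dots,e_h$ be a local basis of $R^2f_*\cO$. Then $\xi=\bigwedge_j\varphi(\sigma^*e_j)$ is a nowhere vanishing horizontal section of $\bigwedge^h\cT$, and $\pi_h(\xi)$ is the determinant of Frobenius in this basis. By Lemma \ref{lem_mult}, it is not identically zero.

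(2) Suppose that there is a relation. Since $1+\fm_y$ is torsion-free, we may take the relation to be primitive. After changing coordinates on $\Gm^h$, we may therefore assume that $q_h(M)=1$. Let $e_1,\dots,e_h$ be the basis of Lemma \ref{lem_Gm}, and put $u_j=\varphi(\sigma^*e_j)$. These are horizontal sections of $\cT$ over $\widehat{\cO}_{Y_k,y}$ with $\pi(u_j)=e_j$. Put $c=c_1(M)$ and
\[\xi=u_1(y)\wedge\dots\wedge u_{h-1}(y)\wedge c.\]
The $u_j(y)$ are independent modulo $\Fil^1$, and $0\neq c\in\Fil^1$, so $\xi\neq0$. On the other hand, Lemma \ref{lem_log} gives
\[\pi_h(\tilde\xi)\equiv\pm\log q_h(M)\cdot e_1\wedge\dots\wedge e_h=0\pmod{\fm_y^s}.\]
This contradicts Lemma \ref{lem_mult}.
\end{proof}

\section{Noether--Lefschetz loci in characteristic zero}\label{sec_Hodge}

\begin{para}\label{par_inputs}
Let $\mathbb{T}$ be a polarized integral variation of Hodge structure on a smooth connected quasi-projective complex variety $Y$, with generic Hodge datum $(G,D)$. For an irreducible subvariety $\Sigma$, let $(G_\Sigma,D_\Sigma)$ be its generic Hodge datum and $m(\Sigma)$ the dimension of its period image. The irreducible components of the loci where given tensors are Hodge are algebraic \cite{CDK}, and are called special subvarieties. Assume that $G$ is almost simple and equal to the connected algebraic monodromy group. We will use the following two theorems.
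\begin{enumerate}
\item[(a)] \cite[Thm.~1.9]{KU}; see also \cite{ES}. Let $(G',D')$ be a strict Hodge subdatum with $\dim D-\dim D'<m(Y)$. Then the points whose Mumford--Tate group lies in a $G(\bQ)$-conjugate of $G'$ are analytically dense in $Y$.
\item[(b)] \cite[Thm.~3.1]{BKU}. There is a dense Zariski open $Y^\circ\subset Y$ such that every special subvariety $\Sigma$ which meets $Y^\circ$ and has $m(\Sigma)>0$ satisfies
\[m(Y)-m(\Sigma)=\dim D-\dim D_\Sigma.\]
\end{enumerate}
\end{para}

\begin{proposition}\label{prop_Hodge}
Let $Y$ be a smooth connected quasi-projective complex variety carrying a smooth projective family of surfaces, with big monodromy and $m(Y)>rh$. Then there is an analytically dense set of points $x\in Y$ admitting Hodge classes $v_1,\dots,v_r\in T_{Y,x}$ with the following properties.
\begin{enumerate}
\item The map $\kappa_v=(\kappa_{v_1},\dots,\kappa_{v_r})$ is surjective. In particular, the Hodge locus of $v$ is smooth of codimension $rh$ at $x$.
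\item The special subvariety $\Sigma$ having this germ as a branch has big monodromy, and satisfies $\rho(\Sigma)=\rho(Y)+r$ and $m(\Sigma)=m(Y)-rh$.
\end{enumerate}
\end{proposition}

\begin{proof}
Twist $T=T_Y$ to weight zero and put $n=\rk T$. Griffiths transversality gives $m(Y)\leq h(n-2h)$, so $n-r>2h\geq4$. Thus \S\ref{par_inputs} applies with $G=\SO(T)$. Shrink $Y^\circ$ so that the period map has constant rank on it.

For independent Hodge classes $v=(v_1,\dots,v_r)$, the subdomain $D_v\subset D$ attached to $\SO(v^\perp)$ has codimension $rh$. Let $\Sigma$ be a component of the Hodge locus of $v$ which meets $Y^\circ$. It is locally cut out by $rh$ equations and is locally a union of fibers of the period map. So
\[m(Y)-m(\Sigma)=\codim\Sigma\leq rh,\]
and $m(\Sigma)>0$. Since $D_\Sigma\subset D_v$, statement (b) forces $\codim\Sigma=rh$ and $\dim D_\Sigma=\dim D_v$.

The complex Lie algebra of $G_\Sigma$ therefore contains all the Hodge components of $\mathfrak{so}(v^\perp)_\bC$ of type other than $(0,0)$. These generate a nonzero ideal, and $\mathfrak{so}(v^\perp)_\bC$ is simple because $n-r\geq5$. Hence $G_\Sigma=\SO(v^\perp)$. The connected monodromy group of $\Sigma$ is normal in $G_\Sigma$ \cite{And}, and it is nontrivial because $m(\Sigma)>0$. So it equals $\SO(v^\perp)$. Thus every such $\Sigma$ satisfies (2).

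It remains to obtain (1) on a dense subset of $Y^\circ$. By (a), some point of $Y^\circ$ carries $r$ independent Hodge classes $v$. Trivialize $T$ on a small ball $U\subset Y^\circ$ around it, and consider the manifold
\[I=\{(t,\lambda)\in U\times T_\bC^r\mid\lambda_1,\dots,\lambda_r\in\Fil^1_t\},\]
of dimension $\dim Y+r(n-h)$. We have just seen that the fiber of $I\to T_\bC^r$ over $v$ has dimension $\dim Y-rh=\dim I-rn$. So this projection is a submersion at some point $(t,\lambda)$, which means that $\kappa_\lambda$ is surjective.

Now $\kappa_\lambda$ depends only on $\lambda$ modulo $\Fil^2$, and its surjectivity is a Zariski open condition on $\lambda$. So it also holds for some real $\lambda$ of type $(1,1)$ at $t$. By real analyticity, it holds on a dense open subset of the total space over $Y$ of $r$-tuples of real $(1,1)$-classes.

We finish with Green's argument. Let $(t,\lambda)$ lie in this subset. By the implicit function theorem, every real $\lambda'$ close to $\lambda$ lies in $(\Fil^1_{t'})^r$ for some $t'$ close to $t$, and $\kappa_{\lambda'}$ is still surjective there. It suffices to take $\lambda'$ rational.
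\end{proof}

\section{Proofs of Theorems \ref{thm_main}, \ref{thm_seed} and \ref{thm_Tate}}\label{sec_pf}

\begin{para}\label{par_W}
Let $x\in V(\bC)$, and let $v_1,\dots,v_r\in T_{V_\bC,x}$ be Hodge classes with $\kappa_v$ surjective. Their Hodge locus is a smooth germ $\cW$ of codimension $rh$, and it is a branch of an algebraic subvariety. Take a suitable connected \'etale neighborhood $W$ of the corresponding point in the normalization of that subvariety. We may arrange that:
\begin{itemize}
\item $W$ is smooth of dimension $\dim V-rh$, and $W\to V_\bC$ is unramified;
\item nonzero multiples of the $v_i$ are the classes of line bundles $L_i$ on $\sX_W$, and the map $(\kappa_{L_i})_i$, defined on the tangent space of $V$, is surjective at every point of $W$;
\item there are line bundles on $\sX_W$ as in \S\ref{par_spread}.
\end{itemize}
We spread these data and properties out over a finitely generated subring $R\subset\bC$ containing $\cO_E[1/N]$. Write $\cT_W$ for the bundle $\cT$ on $W$.

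The image of $\Spec R$ in $\Spec\cO_E$ contains a dense open subset. Hence, for all but finitely many $\fp$, the variety $V_\fp$ is the base change of $V$ along some $R\to\overline{\bF}_p$. We may therefore enlarge or localize $R$ finitely many times.
\end{para}

\begin{proposition}\label{prop_one}
Suppose that $W$ has big monodromy. After localizing $R$, the following holds for every $R\to k$. If some weakly ordinary point $y\in W(k)$ carries a line bundle $M$ with $0\neq c_1(M)\in\cT_{W,y}$, then $\NL_r(V_k)$ is Zariski dense in $V_k$.
\end{proposition}

\begin{proof}
Let $S$ be the complete local ring of $V_k$ at the image of $y$. Hypothesis (1) of Theorem \ref{thm_local} holds by construction, so $S/(q_j(L_i)-1)_{i,j}$ is regular of dimension $\dim V-rh$. Since the $L_i$ are defined on $\sX_W$, this ring surjects onto $\widehat{\cO}_{W_k,y}$. The dimensions agree, so the surjection is an isomorphism. Hypothesis (2) is now Proposition \ref{prop_red}(2) for $W$.
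\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_seed}]
Locally on $\Delta$, let $\delta$ span the orthogonal complement of $T_\Delta$ in $T_{V_\bC}$. Replacing $\Delta$ by a component of the Hodge locus of $\delta$ containing it does not change $\rho(\Delta)$, and can only enlarge the connected monodromy group and the number of moduli. So we may assume that $\Delta$ is such a component.

Apply Proposition \ref{prop_Hodge} to the smooth locus of $\Delta$. We obtain a point $x$, classes $v_1,\dots,v_r\in T_{\Delta,x}$, and a subvariety $\Sigma\subset\Delta$ with big monodromy. By density, we may choose $x$ so that the Hodge locus of $\delta$ coincides with $\Delta$ near $x$. The map $\kappa_v$ is surjective on $T_x\Delta$, hence on $T_xV$. Let $\cW$ and $W$ be as in \S\ref{par_W}. Then $\cW\cap\Delta$ is the given branch of $\Sigma$.

We claim that $W$ has big monodromy. Since
\[\dim\cW=\dim V-rh>\dim\Delta-rh=\dim\Sigma,\]
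the class $\delta$ is not Hodge on all of $\cW$. Hence $T_{W,x}=T_{\Sigma,x}\oplus\bQ\delta$. By the theorem of the fixed part, the connected monodromy group of $W$ does not fix $\delta$. Its Lie algebra thus strictly contains $\mathfrak{so}(T_\Sigma)$. The quotient $\mathfrak{so}(T_W)/\mathfrak{so}(T_\Sigma)\cong T_\Sigma$ is an irreducible $\mathfrak{so}(T_\Sigma)$-module, and the claim follows.

Choose a smooth connected variety $\Sigma'$ with a map to $W$, which is an \'etale neighborhood of $x$ in the branch $\cW\cap\Delta$. We may assume that $\sX_{\Sigma'}$ carries line bundles as in \S\ref{par_spread}, as well as a line bundle $M$ whose class is a nonzero multiple of $\delta$. This class is orthogonal to the generic N\'eron--Severi group of $W$, and $M^2\neq0$ by the Hodge index theorem. Enlarge $R$ so that these data are defined over $R$, the integer $M^2$ is invertible, and Proposition \ref{prop_red} holds for $\Sigma'$.

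Now let $R\to k$ be any homomorphism. By Proposition \ref{prop_red}(1), the variety $\Sigma'_k$ has a weakly ordinary point. Let $y$ be its image in $W(k)$. The class $c_1(M)$ lies in $\cT_{W,y}$, and it is nonzero because $M^2\neq0$ in $k$. We conclude by Proposition \ref{prop_one}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Apply Proposition \ref{prop_Hodge} to $V_\bC$ with one class. This gives a subvariety $\Delta$ with big monodromy, $\rho(\Delta)=\rho(V_\bC)+1$ and $m(\Delta)=m(V_\bC)-h>rh$. So Theorem \ref{thm_seed} applies.
\end{proof}

For the last theorem we need the following standard fact.

\begin{lemma}\label{lem_parity}
In the situation of \S\ref{par_spread}, suppose that $\rk T_Y$ is odd. Let $y$ be a point of $Y$ with values in $\overline{\bF}_p$ such that $X=\sX_y$ satisfies the Tate conjecture. Then there is a line bundle $M$ on $X$ with $0\neq c_1(M)\in\cT_y$.
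\end{lemma}

\begin{proof}
Under the Tate conjecture, the Picard rank of $X$ is the number of Frobenius eigenvalues on $H^2(X,\bQ_\ell(1))$ which are roots of unity \cite[\S2]{Tate}. The other eigenvalues come in pairs $\alpha,\alpha^{-1}$. So the Picard rank has the parity of $b_2(X)$, and it must exceed the number of the $N_i$. Choose $M$ orthogonal to the $N_i$ and primitive in $\NS(X)$ modulo torsion.

It remains to see that $c_1\colon\Pic(X)/p\to H^2_{\dR}(X)$ is injective. This map factors as
\[\Pic(X)/p\hookrightarrow H^1_{\text{\'et}}(\Omega^1_{\log})\to H^1(Z^1)\to H^2(\Omega^{\geq1})\to H^2_{\dR}(X),\]
where $Z^1$ is the sheaf of closed $1$-forms. The kernel of the second arrow is the cokernel of $1-C\colon H^0(Z^1)\to H^0(\Omega^1)$, where $C$ is the Cartier operator. By degeneration, the source and target are the same finite-dimensional space, so $1-C$ is surjective. The third arrow is injective because the cone of $Z^1[-1]\to\Omega^{\geq1}$ has cohomology only in degree $2$. The last arrow is injective by degeneration.
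\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Tate}]
Suppose first that $\rk T_{V_\bC}$ is even. Apply Proposition \ref{prop_Hodge} with $r=1$, and let $W$ be as in \S\ref{par_W}. Then $W$ has big monodromy and $\rk T_W$ is odd. Proposition \ref{prop_red}(1) and Lemma \ref{lem_parity} provide the point and the line bundle required by Proposition \ref{prop_one}.

If $\rk T_{V_\bC}$ is odd, let $Y$ be a finite \'etale cover of $V_\bC$ as in \S\ref{par_spread}. By Lemma \ref{lem_parity} and Proposition \ref{prop_red}(2), every weakly ordinary point of $Y_{\overline{\bF}_p}$ carries a line bundle $M$ with $q(M)$ of infinite order. Such a point lies in $\NL_1$, by Lemma \ref{lem_jump} with $B=k$. These points are dense by Proposition \ref{prop_red}(1).
\end{proof}

\section{Application to some classical families}\label{sec_app}

We use Deligne's theorem that the monodromy group of the vanishing cohomology of the hyperplane sections of a smooth projective threefold is either finite or Zariski dense in the orthogonal group \cite[Thm.~4.4.1]{Del80}. Over $\bC$, it cannot be finite if the period map is nonconstant.

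\begin{proof}[Proof of Corollary \ref{cor_ex}]
(1) Let $V\subset|dH|$ parametrize the smooth surfaces. For $d\gg0$, each of them satisfies the infinitesimal Torelli theorem \cite{Green}, and the kernel of the Kodaira--Spencer map is a quotient of $H^0(Z,T_Z)$. So the fibers of the period map of $V_\bC$ have dimension bounded independently of $d$.

Fix a smooth connected curve $C\subset Z_\bC$, and let $\Delta\subset V_\bC$ consist of the surfaces containing $C$. For $d\gg0$, it is nonempty and irreducible of codimension $O(d)$. We have $p_g=h^0(K_Z+dH)+O(1)$, so Riemann--Roch gives
\[m(\Delta)-p_g\geq h^0(dH)-h^0(K_Z+dH)-O(d)=-\tfrac12(K_Z\cdot H^2)\,d^2-O(d).\]
This is positive for large $d$.

Let $Z'$ be the blow-up of $Z_\bC$ along $C$. The general member of $\Delta$ is isomorphic to its strict transform, which is a general member of a very ample linear system on $Z'$. Both $H^2(Z,\bQ)$ and $H^2(Z',\bQ)$ are spanned by divisor classes. By Deligne's theorem, $V_\bC$ and $\Delta$ have big monodromy, with $\rho(V_\bC)=b_2(Z)$ and $\rho(\Delta)=b_2(Z')=b_2(Z)+1$. Now apply Theorem \ref{thm_seed} with $r=1$.

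(2) For quintics, $p_g=4$ and the number of moduli is $40$ by the infinitesimal Torelli theorem \cite[\S6.3]{Voi03}. The monodromy is big by Deligne's theorem. Since $40>9\cdot4$, Theorem \ref{thm_main} applies with $r=8$.

(3) Let $V$ be the open set of pairs $(a,b)$ whose discriminant is squarefree of degree $12n$. The Weierstrass models form a smooth projective family of elliptic surfaces with irreducible fibers and $p_g=n-1$. This family has $10n-2$ moduli \cite{Kii,Cox} and big monodromy \cite{dJF}. Since $10n-2>10(n-1)$, Theorem \ref{thm_main} applies with $r=9$. So the surfaces of Picard rank at least $11$ are dense modulo large $p$. By the Shioda--Tate formula, they have Mordell--Weil rank at least $9$.
\end{proof}

\end{document}
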